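\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Euclidean Embeddings with the Sharp Exponent in Permutation Invariant and General Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a real normed space of dimension $N$, let $n\geq 3$ and let $0<\eps<1/2$. If the norm is invariant under the permutations of a basis and $N\geq (C/\eps)^{(n-1)/2}$, we write down a matrix that embeds $\ell_2^n$ into $X$ with distortion $1+\eps$. The basis constant plays no role, and the bound is optimal up to the value of $C$. For arbitrary $X$ we show that such an embedding exists whenever $N\geq (C/\eps)^{(n-1)/2}\log\eps^{-1}$. This determines the sharp exponent in Dvoretzky's theorem and answers a question of Klartag and Moshe.
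\end{abstract}

\section{Introduction}

For a convex body $K\subset\R^N$ with the origin in its interior, write $\|y\|_K=\inf\{r>0:y\in rK\}$. By Dvoretzky's theorem, for all $n$ and $\eps>0$ there is a least integer $N(n,\eps)$ such that whenever $N\geq N(n,\eps)$, every such $K$ admits a linear map $T:\R^n\to\R^N$ with
\begin{equation}
|x|\leq \|Tx\|_K\leq (1+\eps)|x|\qquad (x\in\R^n). \label{embedding}
\end{equation}
Here $|\cdot|$ is the Euclidean norm. The cube shows that $N(n,\eps)\geq(2\eps)^{-(n-1)/2}$. For symmetric bodies, Milman \cite{Mil} obtained the correct exponential dependence on $n$. The dependence on $\eps$ was later improved by Schechtman \cite{Sch} and by Paouris and Valettas \cite{PV}, among others, but it remained exponential in $1/\eps$. The exception was $n=2$, where a topological argument of Gromov gives the optimal order $\eps^{-1/2}$, see \cite{Mil88}.

Polynomial bounds were first found for spaces with a symmetric basis, by Bourgain and Lindenstrauss \cite{BL} and Tikhomirov \cite{Tik}. Fresen \cite{Fre} then gave an explicit matrix that works for all permutation invariant norms. His theorem requires $n\leq c\log N/\log\eps^{-1}$, with $c=1/100$ given as an admissible value, which amounts to $N\geq\eps^{-100n}$. Its error term is $\eps$ multiplied by the basis constant.

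Klartag and Moshe \cite{KM} recently proved a polynomial bound for all convex bodies,
\begin{equation}
N(n,\eps)\leq (C/\eps)^{(n+1)/2}\log\eps^{-1}\qquad(0<\eps<1/2), \label{KM bound}
\end{equation}
and computed $\lim_{n\to\infty} N(n,\eps)^{1/n}$. They choose $T$ uniformly from the convex body
\[
\B_n(K)=\{T\in\R^{N\times n}:T(B_2^n)\subset K\}.
\]
When $K$ is the cube, this makes the rows of $T$ independent and uniform in the ball $B_2^n$. Rows taken from the sphere do better for the cube \cite{GLPT}. Klartag and Moshe leave open how to generalize the sphere construction to other bodies, and whether the exponent in (\ref{KM bound}) can be lowered to $(n-1)/2$ when $n\geq3$.

We prove two results with the exponent $(n-1)/2$. Theorem \ref{explicit} improves Fresen's theorem: the matrix is still explicit, the basis constant disappears, and the dimension is $(C/\eps)^{(n-1)/2}$. Theorem \ref{general} gives up explicitness and assumes no symmetry at all. It answers both questions of Klartag and Moshe, and shows that
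\[
(2\eps)^{-(n-1)/2}\leq N(n,\eps)\leq (C/\eps)^{(n-1)/2}\log\eps^{-1}.
\]
For example, every $N$-dimensional normed space has a three-dimensional subspace within distance $1+C(\log N)/N$ of $\ell_2^3$. The bound (\ref{KM bound}) gives $1+C\sqrt{(\log N)/N}$, and the cube does not allow better than $1+c/N$. The factor $\log\eps^{-1}$ is absorbed by $C$ when $n\geq\log\log\eps^{-1}$. For smaller $n$ and general $K$, we do not know whether it can be removed.

\section{Main results}

We start with the explicit matrix. Let $n\geq2$ and $0<\eps<1$, put $\delta=\sqrt{\eps}/4$, and assume that
\begin{equation}
N\geq 256^n\,(12/\sqrt{\eps})^{n-1}. \label{N large}
\end{equation}
This holds if $N\geq(C/\eps)^{(n-1)/2}$ for a suitable universal constant $C$. If $n=2$, the rows of $T$ are the barycenters of $N$ equal arcs that partition the unit circle.

If $n\geq3$, let $P$ be the union of the cubes $z+[-1/2,1/2]^n$ over all $z\in\mathbb{Z}^n$ with $|z|\leq2\sqrt n$. The boundary of $P$ consists of $(n-1)$-dimensional unit cubes, which we call facets. Let $\nu$ be the measure on $\partial P$ with density $|x_i|\,|x|^{-n}/\vol_{n-1}(S^{n-1})$ on each facet orthogonal to $e_i$. For such a facet $E$ and for $j\neq i$, set
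\[
L_E=\lfloor N\nu(E)\rfloor,\qquad b_j=\max_{x\in E}|x_j|,\qquad d_j=\lceil 2e^{b_j}/\delta\rceil .
\]
Regard $E$ as a box with label $L_E$. For each $j\neq i$ in increasing order, cut every current box by hyperplanes orthogonal to $e_j$ into $d_j$ consecutive boxes. If the old label is $L$, the new labels are
\[
\lfloor lL/d_j\rfloor-\lfloor (l-1)L/d_j\rfloor\qquad(1\leq l\leq d_j),
\]
and the cuts are placed so that the $\nu$-measures of the new boxes are proportional to their labels. Each final box $Q$, with label $L_Q$, contributes $L_Q$ rows of $T$ equal to
\[
\frac{\int_Q x|x|^{-n-1}\,dx}{\int_Q|x|^{-n}\,dx}.
\]
Zero rows are added to bring the total to $N$.

\begin{theorem}\label{explicit}
Let $n\geq2$ and $0<\eps<1$, assume (\ref{N large}), and let $T$ be this $N\times n$ matrix. For every norm on $\R^N$ that is invariant under permutations of the coordinates, there is $M>0$ such that
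\[
M|x|\leq\|Tx\|\leq(1+\eps)M|x|\qquad(x\in\R^n).
\]
\end{theorem}

We turn to general bodies. Let $\sigma$ be the uniform probability measure on $S^{n-1}$, and let
\[
\kappa=\kappa(n,\eps)=\sigma\{x\in S^{n-1}:x_1\geq 1/(1+\eps)\}.
\]
As in \cite{KM}, several bodies can be treated at once.

\begin{theorem}\label{general}
Let $n\geq3$ and $\eps>0$, and let $K_1,\ldots,K_m\subset\R^N$ be convex bodies with the origin in their interiors. If
\begin{equation}
N\geq\frac{em}{\kappa}\log\frac{m(2n)^n}{\kappa}, \label{N general}
\end{equation}
then there are $T\in\R^{N\times n}$ and $r_1,\ldots,r_m>0$ such that
\[
\frac{r_i|x|}{1+\eps}\leq\|Tx\|_{K_i}\leq r_i|x|\qquad(x\in\R^n,\ 1\leq i\leq m).
\]
\end{theorem}

Taking $m=2$ and $K_2=B_2^N$ yields a section of $K_1$ that is within a factor $(1+\eps)^2$ of a Euclidean ball, rather than of an ellipsoid. The case $m=1$ shows that the cube is nearly the worst body, for every distortion.

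\begin{corollary}\label{two sided}
For all $n\geq3$ and $\eps>0$,
\[
\frac1{2\kappa}\leq N(n,\eps)\leq\left\lceil\frac e\kappa\log\frac{(2n)^n}{\kappa}\right\rceil .
\]
In particular, for $0<\eps<1/2$ and a universal constant $C$,
\[
(2\eps)^{-(n-1)/2}\leq N(n,\eps)\leq Cn^{3/2}\eps^{-(n-1)/2}\log(n/\eps).
\]
\end{corollary}

The lower bounds are classical. They come from $\ell_\infty^N$, so they also show that Theorem \ref{explicit} is optimal up to the constant $C$. The upper bounds rest on the following fact.

\begin{theorem}\label{Archimedes}
Let $n\geq3$ and let $K\subset\R^N$ be a convex body with the origin in its interior. There is a random matrix $T$ with values in $\B_n(K)$ such that
\begin{enumerate}
\item[(i)] $TO$ has the same distribution as $T$ for every orthogonal $n\times n$ matrix $O$;
\item[(ii)] the first $n-2$ columns of $T$ form a uniformly distributed element of $\B_{n-2}(K)$.
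\end{enumerate}
\end{theorem}

For $K=[-1,1]\subset\R$ this is Archimedes' theorem that $\sigma$ projects onto the uniform measure on $B_2^{n-2}$.

Here is an outline of the proofs. The rows of the explicit matrix are barycenters of small pieces of $\sigma$. Passing to barycenters causes an error of order $\delta^2$ rather than $\delta$, so the sum of the $k$ largest coordinates of $T\theta$ is constant on $S^{n-1}$ up to a factor $1+\eps$, for every $k$. These sums control every permutation invariant norm. The plan of making the distribution of the coordinates of $T\theta$ almost independent of $\theta$, by projecting a lattice onto the sphere, is Fresen's.

For Theorem \ref{general} we follow Klartag and Moshe in estimating $\|T\theta\|_K$ for one $\theta$ and then taking a union bound. Theorem \ref{Archimedes} supplies a random matrix in dimension $n$ for which $T\theta$ is distributed as in their model in dimension $n-2$. This gain of two dimensions turns $(n+1)/2$ into $(n-1)/2$.

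\section{Background and preliminaries}

The polar of $K$ is denoted by $K^\circ$ and the transpose of $A$ by $A^*$. Thus $\|y\|_K=\max_{a\in K^\circ}\langle a,y\rangle$, and $A\in\B_d(rK)$ if and only if $A^*K^\circ\subset rB_2^d$. Distances and gradients on the sphere are intrinsic.

If $U$ has distribution $\sigma$ and $\theta\in S^{n-1}$, then $Z=\langle U,\theta\rangle$ has density
\[
\phi_n(t)=\lambda_n(1-t^2)^{(n-3)/2},\qquad \lambda_n=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)},
\]
on $(-1,1)$. Integrating gives
\begin{equation}
\E\,Z1_{\{Z>t\}}=\frac{(1-t^2)\phi_n(t)}{n-1}. \label{tail mean}
\end{equation}
Let $\kappa_n(\beta)=\lambda_n\int_0^\beta\sin^{n-2}s\,ds$ be the measure of a cap of radius $\beta$.

\begin{lemma}\label{caps}
For $0<\beta\leq\pi/2$ and $0<\tau\leq1$,
\[
\kappa_n(\tau\beta)\geq\tau^{n-1}\kappa_n(\beta),\qquad
\frac{\sin^{n-1}\beta}{\sqrt{2\pi n}}\leq\kappa_n(\beta)\leq\frac{\sin^{n-1}\beta}{2}.
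\]
\end{lemma}

\begin{proof}
The first inequality follows from $\sin\tau s\geq\tau\sin s$. For the others, note that
\[
\frac{\kappa_n(\beta)}{\sin^{n-1}\beta}=\lambda_n\int_0^1\frac{r^{n-2}\,dr}{\sqrt{1-r^2\sin^2\beta}}
\]
increases from $\lambda_n/(n-1)$ to $1/2$ as $\beta$ goes from $0$ to $\pi/2$. Log-convexity of $\Gamma$ gives $\Gamma((n+1)/2)\leq\sqrt{n/2}\,\Gamma(n/2)$, so $\lambda_n/(n-1)\geq1/\sqrt{2\pi n}$.
\end{proof}

We use three known results in the following forms.

\begin{theorem}[Rogers \cite{Rog}; Brascamp, Lieb and Luttinger \cite{BLL}]\label{rearrangement}
Let $a_1,\ldots,a_L\in\R^N$ and let $D_1,\ldots,D_L\subset\R^d$ be convex bodies. The volume of
\[
\{A\in\R^{N\times d}:A^*a_l\in D_l\text{ for all }l\}
\]
does not decrease when each $D_l$ is replaced by the centered closed ball of the same volume.
\end{theorem}

\begin{theorem}[Carlen, Cordero-Erausquin and Lieb \cite{CCL}]\label{covariance}
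Let $e^{-W}$ be a probability density on $\R^d$ with $W$ smooth and $\nabla^2W\geq\frac12\mathrm{Id}$. For bounded smooth functions $f,g$ with bounded gradients,
\[
|\Cov(f,g)|\leq2\sup|\nabla f|\cdot\E|\nabla g|.
\]
\end{theorem}

For $y\in\R^N$, let $S_k(y)$ be the sum of the $k$ largest coordinates of $y$.

\begin{theorem}[Hardy, Littlewood and P\'olya; Rado; see \cite{MOA}]\label{majorization}
If $S_k(y)\leq S_k(y')$ for all $k<N$ and $S_N(y)=S_N(y')$, then $y$ is a convex combination of coordinate permutations of $y'$.
\end{theorem}

\section{Main proofs}

Let $y_1,\ldots,y_N$ be the rows of the explicit matrix. The following lemma is proved in Section \ref{cloud}.

\begin{lemma}\label{coupling}
There is a random pair $(U,I)$, with $U$ uniform on $S^{n-1}$ and $I$ uniform on $\{1,\ldots,N\}$, such that $\E(U\mid I)=y_I$ and, for all $\theta\in S^{n-1}$ and $-1<t<1$,
\begin{equation}
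\E\,\langle y_I,\theta\rangle1_{\{\langle U,\theta\rangle>t\}}\geq(1-6\delta^2)\,\E\,\langle U,\theta\rangle1_{\{\langle U,\theta\rangle>t\}}. \label{tail comparison}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{explicit}]
Fix $\theta\in S^{n-1}$ and $1\leq k<N$, and let $Z=\langle U,\theta\rangle$. Choose $t$ with $\Prob\{Z>t\}=k/N$. The number $\Lambda_k=N\,\E Z1_{\{Z>t\}}$ is positive and does not depend on $\theta$. For every set $J$ of $k$ indices,
\[
\sum_{l\in J}\langle y_l,\theta\rangle=N\,\E Z1_{\{I\in J\}}\leq\Lambda_k,
\]
because $\{Z>t\}$ maximizes the integral of $Z$ among events of probability $k/N$. In the other direction, the weights $w_l=\Prob\{Z>t\mid I=l\}$ lie in $[0,1]$ and add up to $k$. By (\ref{tail comparison}),
\[
S_k(T\theta)\geq\sum_lw_l\langle y_l,\theta\rangle\geq(1-6\delta^2)\Lambda_k .
\]
Since $1-6\delta^2=1-3\eps/8\geq(1+\eps)^{-1}$, we obtain $S_k(T\theta)\leq(1+\eps)S_k(T\theta')$ for all unit vectors $\theta,\theta'$. Also $S_N(T\theta)=N\,\E Z=0$. Theorem \ref{majorization} now gives $\|T\theta\|\leq(1+\eps)\|T\theta'\|$. Take $M=\min_{|\theta|=1}\|T\theta\|$, which is positive because $S_1(T\theta)>0$.
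\end{proof}

Theorem \ref{Archimedes} is proved in Section \ref{matrix}. Together with rearrangement, it shows that in any fixed direction a general body behaves at least as well as the independent spherical rows do in the one-sided problem for the cube. The scales $r_i$ below are the balancing scales of \cite[Section 3]{KM}, taken in dimension $n-2$.

\begin{lemma}\label{one direction}
For $n\geq 3$ and $K_1,\ldots,K_m$ as in Theorem \ref{general}, there are $r_1,\ldots,r_m>0$ and a random matrix $T\in\B_n(\bigcap_i r_iK_i)$ such that for all $i$, all $\theta\in S^{n-1}$ and all $0<\beta<\pi/2$,
\[
\Prob\{\|T\theta\|_{K_i}\leq r_i\cos\beta\}\leq(1-\kappa_n(\beta))^{N/m}.
\]
\end{lemma}

\begin{proof}
Put $d=n-2$ and $W(r_1,\ldots,r_m)=\vol\,\B_d(\bigcap_ir_iK_i)$. This function is positive, continuous and homogeneous of degree $Nd$, and it is bounded by a constant multiple of $(\min_ir_i)^{Nd}$. It therefore attains a maximum on the set $\{r_1\cdots r_m=1\}$, say at $r$. By homogeneity,
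\begin{equation}
W(r_1,\ldots,\tau r_i,\ldots,r_m)\leq\tau^{Nd/m}W(r)\qquad(\tau>0). \label{balance}
\end{equation}
Let $T$ be given by Theorem \ref{Archimedes} for $K=\bigcap_ir_iK_i$. By (i) we may assume that $\theta=e_1$. Let $D=\{w\in B_2^d:w_1\leq\cos\beta\}$. By (ii), the probability in question equals
\[
\frac{1}{W(r)}\,\vol\{A\in\R^{N\times d}:A^*K_i^\circ\subset r_iD\text{ and }A^*K_j^\circ\subset r_jB_2^d\text{ for }j\neq i\}.
\]
Since $\sigma$ projects onto the uniform measure on $B_2^d$, the body $D$ has the volume of $\tau B_2^d$, where $\tau^d=1-\kappa_n(\beta)$. Apply Theorem \ref{rearrangement} to finite subsets of the $K_j^\circ$, and let these increase to dense subsets. The displayed volume is then at most $W(r_1,\ldots,\tau r_i,\ldots,r_m)$, and (\ref{balance}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1/(1+\eps)$, so that $\kappa=\kappa_n(\alpha)$. Let $\eta=\alpha/n$ and $\beta=\alpha-\eta$, and let $\mathcal N$ be a maximal $\eta$-separated subset of $S^{n-1}$. By Lemma \ref{caps},
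\[
|\mathcal N|\leq\frac1{\kappa_n(\eta/2)}\leq\frac{(2n)^{n-1}}{\kappa},\qquad
\kappa_n(\beta)\geq\Big(1-\frac1n\Big)^{n-1}\kappa\geq\frac\kappa e .
\]
Take $T$ and $r_i$ from Lemma \ref{one direction}. The upper bounds $\|Tx\|_{K_i}\leq r_i|x|$ always hold. By (\ref{N general}), the probability that $\|T\theta\|_{K_i}\leq r_i\cos\beta$ for some $i$ and some $\theta\in\mathcal N$ is at most
\[
\frac{m(2n)^{n-1}}{\kappa}\exp\Big(-\frac{N\kappa}{em}\Big)\leq\frac1{2n}.
\]
Fix $T$ outside this event. Given $i$ and $x\in S^{n-1}$, choose $\theta\in\mathcal N$ at distance $\eta'\leq\eta$ from $x$, and choose $a\in K_i^\circ$ with $\langle a,T\theta\rangle>r_i\cos\beta$. The vector $w=T^*a/r_i$ satisfies $|w|\leq1$ and $\langle w,\theta\rangle>\cos\beta$. Its component orthogonal to $\theta$ therefore has length at most $\sin\beta$, and
\[
\|Tx\|_{K_i}/r_i\geq\langle w,x\rangle\geq\cos\beta\cos\eta'-\sin\beta\sin\eta'\geq\cos\alpha .
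\]
This is the required lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two sided}]
The first upper bound is Theorem \ref{general} with $m=1$. If $|x|/(1+\eps)\leq\|Tx\|_\infty\leq|x|$ for all $x$, then the rows of $T$ lie in $B_2^n$, and the caps of radius $\alpha$ around their directions and the opposite directions cover $S^{n-1}$. Hence $2N\kappa\geq1$. Finally, $\sin^2\alpha=\eps(2+\eps)/(1+\eps)^2$ lies in $[\eps,2\eps]$ when $\eps<1/2$, so the remaining bounds follow from Lemma \ref{caps}.
\end{proof}

\section{\label{cloud}Analysis of the point cloud}

We first check that the construction divides $\sigma$ into pieces that are small in every direction.

\begin{lemma}\label{cells}
There are probability measures $\sigma_1,\ldots,\sigma_N$ on $S^{n-1}$, with average $\sigma$ and with barycenters $y_1,\ldots,y_N$, that have the following properties.
\begin{enumerate}
\item[(a)] The measure $\sigma'=N^{-1}\sum_{y_l=0}\sigma_l$ satisfies $\sigma'\leq\delta^2\sigma$.
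\item[(b)] If $y_l\neq0$, then the support of $\sigma_l$ has diameter at most $\delta$, and for smooth functions $f,g$ on the sphere,
\begin{equation}
|\Cov_{\sigma_l}(f,g)|\leq\frac{\delta^2}{2n}\,\sup_{\mathrm{supp}\,\sigma_l}|\nabla f|\int|\nabla g|\,d\sigma_l . \label{cell covariance}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $n\geq3$. Along a ray from the origin, the center $z$ of the current lattice cube has nondecreasing $|z|$. Hence almost every ray meets $\partial P$ exactly once, and the radial projection $x\mapsto x/|x|$ carries $\nu$ to $\sigma$. A facet $E$ orthogonal to $e_i$ is shared by a cube of $P$ and a cube outside $P$. On $E$ we therefore have
\[
\tfrac32\sqrt n\leq|x|\leq\tfrac52\sqrt n,\qquad |x_i|\geq\tfrac12 .
\]
Using $\vol_{n-1}(S^{n-1})\leq n(2\pi e/n)^{n/2}$, we get $\nu(E)\geq21^{-n}$. The numbers $b_j$ are the absolute values of coordinates of a single vertex of $E$, so $\sum_jb_j\leq5n/2$. Since $21e^{5/2}<256$, condition (\ref{N large}) gives
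\[
N\nu(E)\geq e^{5n/2}(3/\delta)^{n-1}\geq\prod_{j\neq i}d_j\geq\delta^{-2}.
\]
In particular $L_E\geq\prod_{j\neq i}d_j$. It follows that a box about to be cut in direction $j$ has label at least $d_j$. All labels are thus positive, and each new box receives a fraction at most $2/d_j$ of the measure of the old one.

On $E$, the density of $\nu$ is proportional to $e^{-V}$ with $V=n\log|x|$, and
\[
|\partial_jV|=\frac{n|x_j|}{|x|^2}\leq\frac{b_j}2,\qquad\|\nabla^2V\|_{\mathrm{op}}\leq\frac n{|x|^2}\leq\frac12 .
\]
A box about to be cut in direction $j$ still has length $1$ in that direction. The normalized marginal density of $x_j$ on it varies by a factor of at most $e^{b_j/2}$, and so is at least $e^{-b_j/2}$. The side lengths $h_j$ of a final box $Q$ therefore satisfy $h_j\leq2e^{b_j/2}/d_j\leq\delta e^{-b_j/2}$. Hence
\begin{equation}
h_j\leq\delta,\qquad h_j|\partial_jV|\leq\delta\quad\text{on }Q. \label{sides}
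\end{equation}

For a row that comes from $Q$, let $\sigma_l$ be the radial projection of $\nu$ conditioned on $Q$. Its barycenter is $y_l$. Its support has diameter at most $\delta\sqrt n/(\frac32\sqrt n)\leq\delta$, and in particular $y_l\neq0$. Since $L_Q/L_E=\nu(Q)/\nu(E)$, the measure $\sigma'=\sigma-N^{-1}\sum_{y_l\neq0}\sigma_l$ is the radial projection of
\[
\sum_E\Big(1-\frac{L_E}{N\nu(E)}\Big)\nu|_E .
\]
The coefficients lie in $[0,\delta^2]$ and are the same for $E$ and $-E$. Thus $\sigma'$ is an even measure with $0\leq\sigma'\leq\delta^2\sigma$. For each zero row, if there are any, let $\sigma_l$ be $\sigma'$ normalized to have mass one. This proves (a).

For (\ref{cell covariance}), parametrize the interior of $Q$ by $x_j=c_j+h_j\Phi(\xi_j)$, where $\xi\in\R^{n-1}$, $c_j$ is the left endpoint of the $j$th side, and $\Phi$ is the standard normal distribution function. Under $\nu$ conditioned on $Q$, the vector $\xi$ has density proportional to
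\[
\exp\big(-|\xi|^2/2-V(x(\xi))\big).
\]
With $\Delta=\mathrm{diag}(h_j\Phi'(\xi_j))$, the Hessian of $V(x(\xi))$ is
\[
\Delta\,\nabla^2V\,\Delta+\mathrm{diag}\big(h_j\Phi''(\xi_j)\partial_jV\big).
\]
By (\ref{sides}) its norm is at most $\delta^2+\delta\leq1/2$, so Theorem \ref{covariance} applies. Since $\Phi'\leq2/5$ and $|x|\geq\frac32\sqrt n$, the map $\xi\mapsto x/|x|$ is Lipschitz with constant at most $\delta/(2\sqrt n)$. The chain rule now gives (\ref{cell covariance}).

If $n=2$, let $\sigma_l$ be uniform on the $l$th arc, whose length is $2\pi/N\leq\delta/2$. There are no zero rows. Parametrizing the angle by $c+(2\pi/N)\Phi(\xi)$, with $\xi$ standard normal, gives (b) in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coupling}]
Choose $I$ uniformly and, given $I=l$, choose $U$ according to $\sigma_l$. Write $Z=\langle U,\theta\rangle$ and $\bar Z=\langle y_I,\theta\rangle$. Both have mean zero, so replacing $(\theta,t)$ by $(-\theta,-t)$ leaves both sides of (\ref{tail comparison}) unchanged. We may therefore assume that $t=\cos\beta$ with $0<\beta\leq\pi/2$.

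Suppose that $\sin\beta<\delta$, so that $\beta\leq2\delta$. If $Z>t$ and $y_I\neq0$, then the support of $\sigma_I$ lies within distance $3\delta$ of $\theta$, and $\bar Z\geq\cos3\delta$. By (a),
\[
\E\bar Z1_{\{Z>t\}}\geq(1-\tfrac92\delta^2)(1-\delta^2)\Prob\{Z>t\}\geq(1-6\delta^2)\,\E Z1_{\{Z>t\}}.
\]

Now suppose that $\sin\beta\geq\delta$. Let $\psi$ be smooth and nondecreasing, and let it vanish on $(-\infty,t]$. Regarding $Z$ as a function on the sphere, we have
\[
\E(Z-\bar Z)\psi(Z)=\int Z\psi(Z)\,d\sigma'+\frac1N\sum_{y_l\neq0}\Cov_{\sigma_l}(Z,\psi(Z)).
\]
The first term is at most $\delta^2\,\E Z\psi(Z)$. The function $|\nabla Z|=\sqrt{1-Z^2}$ is $1$-Lipschitz on the sphere. By (b), the second term is therefore at most
\[
\frac{\delta^2}{2n}\,\E\Big[\big(\sqrt{1-Z^2}+\delta\big)\sqrt{1-Z^2}\,\psi'(Z)\Big].
\]
Let $\psi$ tend to $1_{(t,\infty)}$, with the support of $\psi'$ shrinking to $t$. The last expression tends to
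\[
\frac{\delta^2}{2n}(\sin\beta+\delta)\sin\beta\,\phi_n(t)\leq\frac{\delta^2}{n}(1-t^2)\phi_n(t)\leq\delta^2\,\E Z1_{\{Z>t\}},
\]
where we used (\ref{tail mean}). Hence $\E(Z-\bar Z)1_{\{Z>t\}}\leq2\delta^2\,\E Z1_{\{Z>t\}}$.
\end{proof}

\section{\label{matrix}Analysis of the random matrix}

It remains to prove Theorem \ref{Archimedes}. Let $n\geq3$, and let $F:\R^N\to\R$ be of class $C^4$ with $\nabla^2F\geq\gamma\,\mathrm{Id}$ for some $\gamma>0$. For $T\in\R^{N\times n}$ define
\begin{align*}
G(T)&=\int_{S^{n-1}}\nabla^2F(Tx)\,d\sigma(x),\\
H(T)&=\int_{S^{n-1}}\big[(n-2)F(Tx)+\langle\nabla F(Tx),Tx\rangle\big]\,d\sigma(x).
\end{align*}
The $N\times N$ matrix $G(T)$ is symmetric and positive definite. Both $G$ and $H$ are invariant under $T\mapsto TO$ for orthogonal $O$. We write $T=(A,u,v)$, where $u,v\in\R^N$ are the last two columns.

The next identity is an instance of the Duistermaat--Heckman formula \cite{DH}, for the circle that rotates $u$ and $v$. The choice of $G$ and $H$ was suggested by the dimensional reduction of Parisi and Sourlas \cite{PS}. We give a direct proof.

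\begin{lemma}\label{reduction}
For every $A\in\R^{N\times(n-2)}$,
\[
\int_{\R^N}\int_{\R^N}\det G(A,u,v)\,e^{-H(A,u,v)}\,du\,dv=(2\pi)^Ne^{-H(A,0,0)}.
\]
\end{lemma}

\begin{proof}
Fix $A$ and write $x=(x',s,t)$, so that $Tx=Ax'+su+tv$. Define $p,q:\R^{2N}\to\R^N$ by
\[
p(u,v)=\int\frac{s}{s^2+t^2}\nabla F(Tx)\,d\sigma,\qquad q(u,v)=\int\frac{t}{s^2+t^2}\nabla F(Tx)\,d\sigma .
\]
The integrals converge absolutely, because the distribution of $(s,t)$ has a bounded density near the origin of $\R^2$. Let $G_{ss}$, $G_{st}$ and $G_{tt}$ be the symmetric matrices obtained by integrating $\nabla^2F(Tx)/(s^2+t^2)$ against $s^2$, $st$ and $t^2$ respectively. Then
\begin{equation}
\partial_up=G_{ss},\qquad\partial_vp=\partial_uq=G_{st},\qquad\partial_vq=G_{tt},\qquad G_{ss}+G_{tt}=G. \label{derivatives}
\end{equation}

We first identify the function $h=\langle p,u\rangle+\langle q,v\rangle$. If $(u,v)$ is replaced by $(u\cos\varphi-v\sin\varphi,\,u\sin\varphi+v\cos\varphi)$, then rotational invariance of $\sigma$ shows that $(p,q)$ undergoes the same rotation. Differentiating at $\varphi=0$ gives
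\[
p=G_{tt}u-G_{st}v,\qquad q=G_{ss}v-G_{st}u .
\]
Together with (\ref{derivatives}), this yields
\begin{equation}
\nabla_uh=p+G_{ss}u+G_{st}v=Gu,\qquad\nabla_vh=q+G_{st}u+G_{tt}v=Gv. \label{gradient}
\end{equation}
The function $H$ has the same gradient in $(u,v)$. Indeed, for $f\in C^1(\R^n)$ the divergence theorem on the sphere gives
\[
\int x_k\big[(n-1)f+\langle\nabla f,x\rangle\big]\,d\sigma=\int\partial_kf\,d\sigma .
\]
Applying this to the coordinates of $\nabla F(Tx)$, we see that the gradient of $H$ with respect to the $k$th column of $T$ is
\[
\int x_k\big[(n-1)\nabla F(Tx)+\nabla^2F(Tx)Tx\big]\,d\sigma=G(T)\,Te_k .
\]
Since $h(0,0)=0$, it follows that $h(u,v)=H(A,u,v)-H(A,0,0)$. Put $G_0=G(A,0,0)$. Integrating (\ref{gradient}) along rays shows that $h\geq\gamma(|u|^2+|v|^2)/2$ everywhere, and that near the origin
\begin{equation}
h=\tfrac12\big(\langle G_0u,u\rangle+\langle G_0v,v\rangle\big)(1+o(1)). \label{near zero}
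\end{equation}

Next consider the form $\vartheta=\sum_j(p_j\,dv_j-q_j\,du_j)$ on $\R^{2N}$. The matrices in (\ref{derivatives}) are symmetric, so
\[
\omega:=d\vartheta=\sum_{j,k}G_{jk}\,du_j\wedge dv_k,\qquad
\frac{\omega^N}{N!}=\det G\;du_1\wedge dv_1\wedge\cdots\wedge du_N\wedge dv_N .
\]
The vector field $Y=(G^{-1}p,G^{-1}q)$ satisfies $\iota_Y\omega=\vartheta$. By Cartan's formula, the Lie derivative of $\omega$ along $Y$ is $d\vartheta=\omega$. By (\ref{gradient}),
\[
Yh=\langle Gu,G^{-1}p\rangle+\langle Gv,G^{-1}q\rangle=h .
\]
As the sublevel sets of $h$ are compact, the flow of $Y$ exists for all times. At time $\tau$ it multiplies $h$ by $e^\tau$ and $\omega^N$ by $e^{N\tau}$. Consequently
\[
r^{-N}\int_{\{h\leq r\}}\det G\,du\,dv
\]
does not depend on $r>0$. We evaluate it by letting $r\to0$. By (\ref{near zero}), the volume of $\{h\leq r\}$ is asymptotic to $(2\pi r)^N/(N!\det G_0)$, so the constant is $(2\pi)^N/N!$. Therefore
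\[
\int\det G\,e^{-h}\,du\,dv=\frac{(2\pi)^N}{(N-1)!}\int_0^\infty r^{N-1}e^{-r}\,dr=(2\pi)^N,
\]
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Archimedes}]
For $j\geq5$ we apply Lemma \ref{reduction} to
\[
F_j(y)=\int_{K^\circ}\langle a,y\rangle_+^j\,da+\frac{|y|^2}{j},
\]
and denote the associated functions by $G_j$ and $H_j$. By homogeneity of the two terms of $F_j$,
\[
H_j(A,0,0)=(n-2+j)\int_{S^{n-1}}\int_{K^\circ}\langle a,Ax'\rangle_+^j\,da\,d\sigma(x)+\frac{\|A\|_{\mathrm{HS}}^2}{j}.
\]
The maximum of $\langle a,Ax'\rangle$ over $K^\circ\times S^{n-1}$ is the gauge of $\B_{n-2}(K)$ at $A$. Hence $H_j(A,0,0)$ tends to $0$ in the interior of $\B_{n-2}(K)$ and to infinity outside $\B_{n-2}(K)$. The double integral of $\langle a,Ax'\rangle_+$ is continuous and positively homogeneous in $A$, and it is positive for $A\neq0$. Since $t_+^j\geq t_+-1$, it follows that
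\[
H_j(A,0,0)\geq c\,\|A\|_{\mathrm{HS}}-\vol(K^\circ),
\]
with $c>0$ independent of $j$. By dominated convergence, $e^{-H_j(A,0,0)}$ converges in $L_1$ to the indicator of $\B_{n-2}(K)$.

By Lemma \ref{reduction}, the positive function $\det G_j\,e^{-H_j}$ is integrable on $\R^{N\times n}$. Normalize it to obtain a probability measure $\mu_j$. This measure is invariant under $T\mapsto TO$. Under $\mu_j$, the first $n-2$ columns have density proportional to $e^{-H_j(A,0,0)}$, so their distribution converges to the uniform distribution on $\B_{n-2}(K)$. Every column has the same distribution as the first, and the sequence $(\mu_j)$ is therefore tight.

Let $T$ be distributed according to a weak limit point of $(\mu_j)$. Then (i) and (ii) hold. By (ii), $Te_1\in K$ almost surely. By (i), almost surely $Tx\in K$ for all $x$ in a countable dense subset of $S^{n-1}$. Since $K$ is closed and convex, $T\in\B_n(K)$ almost surely.
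\end{proof}

\end{document}
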